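\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\mld}{\operatorname{mld}}

\begin{document}

\title{Geometry of numbers and dual complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach \emph{successive minima} to the dual complex of a log Calabi--Yau pair whose boundary supports an ample divisor. We prove that Mahler's transference theorem and Minkowski's second theorem hold for them, with constants independent of the birational complexity of the pair. As an application, the volume of a K-semistable Fano variety of dimension $n$ is a product of $n$ such minima, up to a factor depending only on $n$.
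\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A toric pair comes with two dual lattices: one indexes its log canonical places, and the other indexes the characters of the torus. An arbitrary log Calabi--Yau pair $(X,B)$ has a substitute for each of them. The first is the set of rational points of the dual complex $\mathcal{D}(X,B)$, that is, the set of lc places. The second is the ring of regular functions on the complement of $B$. Mirror symmetry predicts that the two are still dual to one another; see \cite{FG09,GHKK18} for cluster varieties.

Mauri and Moraga \cite{MM24} measure the distance from $(X,B)$ to a toric pair by its birational complexity. They show that this invariant can be maximal even in coregularity zero, so that in general there is no torus chart in which to compare places and functions. In this paper, we prove that the quantitative form of lattice duality survives nonetheless. We work in the following setting.

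\begin{definition}\label{def:triple}
A \emph{polarized log Calabi--Yau pair of index $N$} is a triple $(X,B,H)$ such that:
\begin{enumerate}
\item $(X,B)$ is a projective lc pair with $N(K_X+B)\sim 0$,
\item $H$ is an effective ample $\qq$-divisor with $\supp H=\supp B$, and
\item every lc center of $(X,B)$ lies in $\supp B$.
\end{enumerate}
We write $U=X\setminus\supp B$ and $R=\mathcal{O}(U)$.
\end{definition}

By \cite[Theorem 1.7]{MM24}, every log Calabi--Yau $\qq$-pair of coregularity zero has a crepant model carrying such a polarization. By \cite{Bir19}, every klt Fano variety underlies such a triple, with $H=B$ and with $N$ depending only on the dimension.

\subsection{Successive minima}
Let $n=\dim X$. Let $\cE$ be the set formed by the lc places of $(X,B)$ and the prime components of $B$. If $B$ is reduced, then $\cE$ is the set of rational points of $\mathcal{D}(X,B)$. The polarization gives a size to places and to functions:
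\[
\varphi(E):=\ord_E H,\qquad \deg f:=\min\{s\geq 0\mid \operatorname{div}f+sH\geq 0\}.
\]
For a subset $S\subseteq\cE$, we set $R_S:=\{f\in R\mid \ord_Ef\geq 0\text{ for all }E\in S\}$.

\begin{definition}
Let $\cE(t):=\{E\in\cE\mid \varphi(E)\leq t\}$. For $1\leq i\leq n$, the \emph{$i$-th minimum of the dual complex} is
\[
\lambda_i:=\min\{t\mid \trdeg R_{\cE(t)}\leq n-i\}.
\]
The \emph{$i$-th minimum of $R$} is the least number $d_i$ such that $R$ contains $i$ algebraically independent functions of degree at most $d_i$.
\end{definition}

For a toric pair, $\cE$ is the set of primitive lattice vectors and $\varphi$ is the gauge function of a polytope $P$. If $P=-P$, then the $\lambda_i$ are Minkowski's successive minima of $P$, and the $d_i$ are those of the polar polytope.

\subsection{Regular functions and dual complexes}
Our main theorem extends Mahler's transference theorem \cite[Chapter VIII]{Cas59} to all polarized log Calabi--Yau pairs.

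\begin{theorem}\label{theorem:transference}
There is a constant $C=C(n,N)$ satisfying the following. Let $(X,B,H)$ be a polarized log Calabi--Yau pair of dimension $n$ and index $N$. Then
\[
1\leq \lambda_i\, d_{n+1-i}\leq C\qquad\text{for every } 1\leq i\leq n.
\]
Furthermore, the regular functions of degree at most $C/\lambda_1$ generate the field $\cc(X)$.
\end{theorem}

The left inequality is elementary: a function of small degree has no pole along a place of small size. The right inequality says that this is the only obstruction to the existence of functions of small degree. No bound is imposed on the singularities of $X$, on $H^n$, on the coregularity, or on the birational complexity.

\subsection{Volumes and Seshadri constants}
Minkowski's second theorem concerns symmetric convex bodies. We say that $H$ has \emph{asymmetry at most $\sigma$} if $\ord_ED\leq\sigma\varphi(E)$ for every $E\in\cE$ and every effective $D\sim_\qq H$. A symmetric polytope gives $\sigma=2$.

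\begin{theorem}\label{theorem:min}
Let $(X,B,H)$ be as in Theorem~\ref{theorem:transference}, and let $x\in X$ be a general point. There is $C=C(n,N)$ such that the Seshadri constant and the volume of $H$ satisfy
\[
C^{-1}\lambda_1\leq\varepsilon(H,x)\leq C\lambda_1
\qquad\text{and}\qquad
H^n\geq C^{-1}\lambda_1\cdots\lambda_n.
\]
If $H$ has asymmetry at most $\sigma$, then there is $C'=C'(n,N,\sigma)$ such that
\[
H^n\leq C'\lambda_1\cdots\lambda_n.
\]
\end{theorem}

Example~\ref{ex:asym} shows that the last inequality needs a bound on the asymmetry. Not all of convex geometry carries over: in Example~\ref{ex:mahler}, we show that the analog of Mahler's lower bound for the volume product fails.

\subsection{Fano varieties}
Let $\mld(X)\leq 1$ be the smallest log discrepancy of a prime divisor over $X$. We write $a\asymp b$ if $a/b$ lies between two positive constants depending only on the dimension. For a Fano variety $X$, we compute the $\lambda_i$ with respect to $(X,B,B)$, where $B$ is any $N$-complement and $N=N(n)$ is as in \cite{Bir19}. For an lc place $E$, the number $\varphi(E)$ is then the log discrepancy of $E$ with respect to $X$.

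\begin{theorem}\label{theorem:fano}
Let $X$ be a klt Fano variety of dimension $n$ and let $\mu=\mld(X)$. There is $c=c(n)>0$ such that the following statements hold:
\begin{enumerate}
\item $\varepsilon(-K_X,x)\geq c\mu$ at a general point, and $(-K_X)^n\geq c\mu^n$,
\item $|-mK_X|$ is birational for every multiple $m$ of $N$ with $m\geq 1/(c\mu)$, and
\item if $X$ is K-semistable, then
\[
\varepsilon(-K_X,x)\asymp\lambda_1\asymp\mu\qquad\text{and}\qquad(-K_X)^n\asymp\lambda_1\cdots\lambda_n.
\]
\end{enumerate}
\end{theorem}

The orders in (1) and (2) are optimal; see Example~\ref{ex:sharp}. In the K-semistable case, the bound $(-K_X)^n\leq C\mu$ was known from the theory of normalized volumes; see \cite{Liu18,LLX20}. Statement (3) determines the order of the volume from both sides.

\subsection{Previous work and strategy}
Ambro and Ito \cite{AI20} defined successive minima of a line bundle through orders of vanishing at a general point. They proved that the volume is comparable to their product, and they compared them with Minkowski's minima for toric varieties. Our minima are defined on the boundary instead, and the point of this paper is to compare them with functions and volumes when no torus is present.

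The proofs rest on Birkar's boundedness theorems \cite{Bir21,Bir23a,Bir23b}, the last one in the form due to Birkar and Chen \cite{BC}. Inducting along a tower of fibrations is a familiar strategy; see, e.g., \cite{Bir23b,MM24}. In our tower, the total space has places of arbitrarily small log discrepancy. We arrange that all of them are horizontal, so that the base has bounded singularities. At each stage, a rounding argument produces functions of small degree. At the threshold where this stops working, a bounded fiber produces places of small size.

We do not settle the question of Koll\'ar and Xu \cite{KX16} that motivates \cite{MM24}. Our results concern the lattice points of the dual complex, and say nothing about its homeomorphism type. The constants are not made explicit.

\section{Preliminaries}

In this section, we recall the boundedness results that we need and fix our terminology about models. We work over $\cc$. We denote log discrepancies by $a_E(X,B)$. A \emph{fibration} is a projective surjective morphism of normal varieties with connected fibers; it may be birational.

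\subsection{The canonical bundle formula}
Let $(Y,\Lambda)$ be a $\qq$-pair and $\pi\colon Y\to Z$ a fibration. Assume that $(Y,\Lambda)$ is lc over the generic point of $Z$ and that $K_Y+\Lambda\sim_\qq\pi^*D_Z$. By \cite{Amb04,FG14}, there is a generalized pair $(Z,B_Z,\bM)$ with $K_Z+B_Z+\bM_Z\sim_\qq D_Z$. Its log discrepancies are
\begin{equation}\label{eq:cbf}
a_P(Z,B_Z,\bM)=\inf_E\frac{a_E(Y,\Lambda)}{m_E},
\end{equation}
where $E$ runs over the divisors over $Y$ such that $\ord_E$ restricts to $m_E\ord_P$ on $\cc(Z)$, with $m_E\geq 1$. We call such divisors \emph{vertical}.

\subsection{Boundedness}
We use the following four statements.

\begin{theorem}[\cite{Bir23b,BC}]\label{thm:bc}
For every $n$ and $\epsilon>0$ there is $\delta>0$ with the following property. In the above setting, assume that $\dim Y\leq n$, that $(Y,\Lambda)$ is klt, that $Y$ is of Fano type over $Z$, and that $a_E(Y,\Lambda)\geq\epsilon$ for every vertical $E$. Then $(Z,B_Z,\bM)$ is generalized $\delta$-lc.
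\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Bir23a}}]\label{thm:pol}
For every $n$ and $\delta>0$ there is $l$ with the following property. Let $Z$ be a $\delta$-lc projective variety of dimension at most $n$. Let $L$ be a nef and big integral divisor such that $L-K_Z$ is pseudo-effective. Then $|lL|$ is birational.
\end{theorem}

\begin{theorem}[\cite{Bir21}]\label{thm:bab}
Fix $n$ and $\delta>0$. The projective varieties $G$ of dimension at most $n$ that admit a big boundary $\Lambda$ with $(G,\Lambda)$ $\delta$-lc and $K_G+\Lambda\sim_\qq0$ form a bounded family.
\end{theorem}

\begin{theorem}[\cite{Bir21}]\label{thm:lct}
For every $n$, $r$ and $\delta>0$ there is $\eta>0$ with the following property. Let $(G,\Lambda)$ be a projective $\delta$-lc pair of dimension $g\leq n$, and let $A$ be very ample with $A^g\leq r$. Let $T\geq0$ be $\qq$-Cartier. If $A-\Lambda$ and $A-T$ are pseudo-effective, then $(G,\Lambda+\eta T)$ is lc.
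\end{theorem}

We need the last two statements for generalized pairs.

\begin{lemma}\label{lem:bounded}
Let $G$ be a variety of Fano type of dimension $1\leq g\leq n$. Let $(G,B_0,\bM_0)$ be a generalized $\delta$-lc log Calabi--Yau $\qq$-pair. There are $r$ and $0<\eta<1$, depending only on $n$ and $\delta$, such that:
\begin{enumerate}
\item there is a very ample divisor $A$ with $A^g\leq r$ and $-K_G\cdot A^{g-1}\leq r$, and
\item if $(G,B_1,\bM_1)$ is any generalized $\qq$-pair with $K_G+B_1+\bM_{1,G}\sim_\qq0$, not necessarily lc, then every divisor $P$ over $G$ satisfies
\[
(1-\eta)\,a_P(G,B_0,\bM_0)+\eta\, a_P(G,B_1,\bM_1)\geq0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a klt pair $(G,\Xi)$ with $-(K_G+\Xi)$ ample. On a log resolution where $\bM_0$ descends, the sum of $\bM_0$ and the pull-back of $-(K_G+\Xi)$ is nef and big. Hence, it is $\qq$-linearly equivalent to an effective divisor with arbitrarily mild singularities. Let $D$ be the push-forward of this divisor. Then $(G,\frac12(B_0+\Xi+D))$ is a $\frac\delta3$-lc log Calabi--Yau pair with big boundary. Theorem~\ref{thm:bab} gives (1).

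For (2), we replace $G$ by a small $\qq$-factorialization, which is bounded for the same reason. We choose $A$ of bounded degree with $A+K_G$ pseudo-effective. As above, we find effective divisors $D_i\sim_\qq\bM_{i,G}+A$ such that $(G,B_0+D_0)$ is $\frac\delta2$-lc and
\[
a_P(G,B_i+D_i)\leq a_P(G,B_i,\bM_i)\quad\text{for all }P.
\]
Theorem~\ref{thm:lct}, applied with $2A$, shows that $(G,B_0+D_0+\eta(B_1+D_1))$ is lc. So is the pair with boundary $(1-\eta)(B_0+D_0)+\eta(B_1+D_1)$. This proves (2).
\end{proof}

\subsection{Models and gauges}
From now on, $(X,B,H)$ is a polarized log Calabi--Yau pair of dimension $n$ and index $N$. Unless otherwise stated, $C$ and $c$ denote positive constants that depend only on $n$ and $N$ and may change from line to line.

Log discrepancies of $(X,B)$ lie in $\frac1N\zz$. For $E\in\cE$, we put
\[
b_E:=1-a_E(X,B)\in[1/N,1].
\]
For small $\eta>0$, the pair $(X,B-\eta H)$ is klt and log Fano. Every $E\in\cE(t)$ has log discrepancy less than $1$ with respect to it once $\eta$ is small enough. Hence, each set $\cE(t)$ is finite, and $\varphi$ has a positive minimum.

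A \emph{model} is a $\qq$-factorial projective variety $Y$, birational to $X$, such that each prime divisor of $Y$ either belongs to $\cE$ or is a divisor of $U$. We write $B_Y=\sum b_EE$, the sum running over the divisors of $Y$ that belong to $\cE$. Then $(Y,B_Y)$ is crepant birational to $(X,B)$. A model is \emph{full} if it contracts no divisor of $U$.

Every model is of Fano type \cite[\S2.2]{MM24}. By \cite{BCHM10}, it is a Mori dream space, and any finite subset of $\cE$ can be extracted over it. In particular, nef divisors on a model are semiample, and the MMP for any divisor terminates.

A \emph{gauge} is a function $\psi\geq\varphi$ on $\cE$ of the form $\psi(E)=\ord_EH'$, where $H'$ is a nef $\qq$-divisor on a full model $Y$, supported on $B_Y$. The function $\varphi$ is a gauge.

\section{Balanced sets of places}

In this section, we set up the inductive step of the proof.

\begin{definition}
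For a finite set $S\subset\cE$, let $K_S$ be the algebraic closure in $\cc(X)$ of the fraction field of $R_S$. We say that $S$ is \emph{balanced} if $\ord_E$ is trivial on $K_S$ for every $E\in S$. We set $\|S\|:=\max_{E\in S}\varphi(E)/b_E$, and $\|\emptyset\|=0$.
\end{definition}

The empty set is balanced, with $K_\emptyset=\cc(X)$. For the rest of this section, we fix a balanced set $S$ with $m:=\trdeg K_S\geq1$. A divisor over $X$ is \emph{horizontal} if its valuation is trivial on $K_S$, and \emph{vertical} otherwise. We only consider gauges $\psi$ that agree with $\varphi$ on $S$.

For a rational number $s>0$ and an integer $k\geq1$, put
\[
V_k(\psi,s):=\bigl\{f\in R_S\ \big|\ \ord_Ef\geq k\bigl(b_E-\psi(E)/s\bigr)\text{ for all vertical }E\in\cE\bigr\}.
\]
We say that $s$ is \emph{feasible} for $\psi$ if, for some $k$, the ratios of elements of $V_k(\psi,s)$ generate a field of transcendence degree $m$. Let $\tau(\psi)$ be the supremum of the feasible numbers, or $0$ if there is none.

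Feasibility is preserved by decreasing $s$ and by increasing $\psi$. Moreover, $\tau(2\psi)=2\tau(\psi)$. For large $s$, the elements of $V_k(\psi,s)$ have no poles on a full model, so $\tau(\psi)$ is finite.

\subsection{A model with mild vertical singularities}
The following construction realizes the spaces $V_k(\psi,s)$ as adjoint linear systems. Fix a gauge $\psi=\ord H'$ and a rational number $s_1\geq\|S\|$, $s_1>0$. For rational $s>0$ in $[\|S\|,s_1]$, let
\[
\Delta_s:=\sum_{E\in\cE\ \mathrm{horizontal}}\max\{b_E-\psi(E)/s,\,0\}\,E.
\]
This is a finite sum, and it increases with $s$.

Take a full model $W_0$ on which $H'$ descends and on which $S$ and the components of $\Delta_{s_1}$ are divisors. The pair $(W_0,\Delta_{s_1})$ is klt, since $\Delta_{s_1}\leq(1-\eta)B_{W_0}$ for some $\eta>0$. Let $W\to W_0$ extract the finitely many exceptional $E\in\cE$ with $a_E(W_0,\Delta_{s_1})<1$. Then
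\begin{equation}\label{eq:exc}
a_E(W,\Delta_s)\geq1\quad\text{for every }E\in\cE\text{ exceptional over }W.
\end{equation}
On $W$, we define
\[
D_s:=H'/s-B_W+\Delta_s\sim_\qq K_W+\Delta_s+H'/s.
\]
The horizontal coefficients of $D_s$ are non-negative, and they vanish along $S$. The coefficient along a vertical $E\in\cE$ is $\psi(E)/s-b_E$.

\begin{lemma}\label{lem:sections}
We have $H^0(W,kD_s)=V_k(\psi,s)$. In particular, $\kappa(D_s)\leq m$, with equality if and only if $s$ is feasible.
\end{lemma}

\begin{proof}
An element of $V_k(\psi,s)$ has order zero along horizontal divisors, so it is a section of $kD_s$. Conversely, a section of $kD_s$ is regular on $U$ and along $S$, so it lies in $R_S$. It satisfies the required inequality along the vertical divisors of $W$. If $E\in\cE$ is exceptional over $W$, then \eqref{eq:exc} gives
\[
\ord_E(B_W-\Delta_s)=a_E(W,\Delta_s)-(1-b_E)\geq b_E.
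\]
Hence $\ord_ED_s\leq\psi(E)/s-b_E$, and the inequality holds along $E$ as well.
\end{proof}

\begin{lemma}\label{lem:descent}
There is $\delta=\delta(n,N)>0$ satisfying the following. Let $D=D_s+\Theta$, where $\Theta$ is a $\qq$-divisor with $0\leq\Theta\leq\frac12(B_W-\Delta_s)$. Let $W\dashrightarrow Y$ be a $D$-non-positive birational contraction to a model. Let $\pi\colon Y\to Z$ be a fibration with $\cc(Z)=K_S$ and $D_Y\sim_{\qq,Z}0$. Then:
\begin{enumerate}
\item $D_Y=\pi^*D_Z$ for a $\qq$-Cartier divisor $D_Z$,
\item $D_Z\sim_\qq K_Z+B_Z+\bM_Z$ for a generalized $\delta$-lc pair $(Z,B_Z,\bM)$, and
\item if a prime divisor $E\subset Y$ dominates a prime divisor of $Z$, then $m_E\leq1/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The horizontal part of $D_Y$ is effective, and it is numerically trivial on a general fiber. Hence, it is zero, and (1) follows.

Let $\Gamma\sim_\qq H'/s$ be a general effective divisor with small coefficients. The pair $(W,\Delta_s+\Theta+\Gamma)$ is klt. By Bertini's theorem, for every divisor $E$ over $W$ we have
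\[
a_E(W,\Delta_s+\Theta+\Gamma)\geq\tfrac12a_E(W,\Delta_s+\Theta)\geq\tfrac14\bigl(a_E(W,\Delta_s)+a_E(W,B_W)\bigr).
\]
Assume that $E$ is vertical. If $E$ is not an lc place, then $a_E(W,B_W)\geq1/N$. If it is an lc place, then $a_E(W,\Delta_s)\geq1$, either by \eqref{eq:exc} or because $\Delta_s$ is horizontal. Thus, vertical log discrepancies are at least $1/(4N)$.

Since $D\sim_\qq K_W+\Delta_s+\Theta+\Gamma$, the same bound holds on $Y$. Theorem~\ref{thm:bc} gives (2). Finally, \eqref{eq:cbf} gives $\delta\leq1/m_E$.
\end{proof}

\subsection{Functions of small degree}
Below the threshold, we obtain functions by rounding $D_s$ to a divisor with bounded denominators.

\begin{proposition}\label{prop:functions}
Let $s\geq\|S\|$ be feasible for $\varphi$. Then the elements of $R_S$ of degree at most $C/s$ generate the field $K_S$.
\end{proposition}

\begin{proof}
We take $\psi=\varphi$ and $s_1=s$. Let $\Theta$ be the divisor with coefficients in $[0,\frac1{2N})$ for which $D:=D_s+\Theta$ has coefficients in $\frac1{2N}\zz$. The coefficient of $D_s$ vanishes along $S$ and along $\supp\Delta_s$, so $\Theta$ contains none of these divisors. Since $b_E\geq1/N$, we obtain $\Theta\leq\frac12(B_W-\Delta_s)$. Moreover, $D\leq H/s$, and the sections of the multiples of $D$ lie in $R_S$. Hence $\kappa(D)=m$.

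Run a $D$-MMP, and let $\pi\colon Y\to Z$ be the fibration onto the ample model. Then $\cc(Z)=K_S$. By Lemma~\ref{lem:descent}, we have $D_Y=\pi^*D_Z$ with $D_Z$ ample, and $L:=qD_Z$ is integral for $q=2N\cdot\lfloor1/\delta\rfloor!$.

On a small $\qq$-factorialization of $Z$, which is $\delta$-lc, the divisor
\[
L-K_Z\sim_\qq(q-1)D_Z+B_Z+\bM_Z
\]
is pseudo-effective. By Theorem~\ref{thm:pol}, the system $|lL|$ is birational for a bounded $l$. Its sections are sections of $lqD\leq(lq/s)H$. Thus, they are elements of $R_S$ of degree at most $lq/s$.
\end{proof}

\subsection{Places of small size}
At the threshold, we obtain a larger balanced set.

\begin{proposition}\label{prop:places}
Let $\psi$ be a gauge with $\tau:=\tau(\psi)>\|S\|$. Then there is a balanced set $S'\supset S$ with
\[
\trdeg K_{S'}<m\qquad\text{and}\qquad\|S'\|\leq C\tau.
\]
If $S=\emptyset$ and $\psi=\varphi$, then a general point of $X$ lies on a curve $\gamma$ with $H\cdot\gamma\leq C\tau$.
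\end{proposition}

\begin{proof}
We construct $W$ for some $s_1>\tau$. The divisor $D_s$ is piecewise affine in $1/s$. The effective cone of $W$ has a finite rational polyhedral decomposition into Mori chambers \cite{HK00}. Hence, $\tau$ is rational. Furthermore, for $s<\tau$ close to $\tau$, the classes $D_s$ lie in the relative interior of a single cone of the decomposition.

Let $Y$ be a minimal model for such a $D_s$, and let $\pi\colon Y\to Z$ be its ample model. Then $\cc(Z)=K_S$. The map $W\dashrightarrow Y$ is $D_\tau$-non-positive, and $D_{\tau,Y}$ is the pull-back of a semiample class on $Z$. We apply Lemma~\ref{lem:descent} to $D=D_\tau$, and write $D_{\tau,Y}=\pi^*D_Z$. Let $Z\to Z'$ be the fibration defined by $D_Z$.

\medskip
\emph{Step 1: We show that $\dim Z'<m$.}

Otherwise, $D_Z$ is big. Choose an effective Cartier divisor $A_Z$ on $Z$ containing the centers of all vertical components of $B_W$. For small $\eta>0$, the divisor $D_Z-\eta A_Z$ is big. The sections of its multiples are sections of multiples of $D_\tau$, with extra vanishing along each vertical component of $B_W$. They have order zero along horizontal divisors. Hence, they are sections of multiples of $D_s$ for $s>\tau$ close to $\tau$. This contradicts the definition of $\tau$.

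\medskip
\emph{Step 2: We bound the coefficients of $D_Z$ that are horizontal over $Z'$.}

Let $G$ be a general fiber of $Z\to Z'$, of dimension $g\geq1$. It is of Fano type, and it carries a generalized $\delta$-lc log Calabi--Yau structure. Let $A$ and $r$ be as in Lemma~\ref{lem:bounded}.

Let $B_Z^0$ be the discriminant of $(Y,B_Y)\to Z$. The moduli part is pseudo-effective on $G$, so $B_Z^0|_G\cdot A^{g-1}\leq r$. Let $P\subset Z$ be a prime divisor, and let $E\subset Y$ be a prime divisor dominating it. We put $b_E=0$ if $E\notin\cE$. Then
\[
\operatorname{coeff}_PB_Z^0\geq1-\frac{1-b_E}{m_E}\geq\frac{b_E}{m_E}
\qquad\text{and}\qquad
\operatorname{coeff}_PD_Z\geq-\frac{b_E}{m_E}.
\]
Thus, $D_Z+B_Z^0$ is effective. Its degree on $G$ is at most $r$, because $D_Z|_G\equiv0$. We conclude that $\operatorname{coeff}_PD_Z\leq r$ whenever $P$ dominates $Z'$.

\medskip
\emph{Step 3: We construct $S'$.}

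Let $S'$ consist of $S$ together with the components of $B_Y$ that dominate a divisor of $Z$ horizontal over $Z'$. For each new element $E$, Step 2 and Lemma~\ref{lem:descent}(3) give
\[
\psi(E)/\tau-b_E=m_E\operatorname{coeff}_PD_Z\leq r/\delta.
\]
Since $\varphi\leq\psi$, we get $\|S'\|\leq C\tau$.

Let $f\in R_{S'}\subset\cc(Z)$. If $f$ had a pole along a divisor of $Z$ dominating $Z'$, then it would have a pole along a divisor of $Y$ that meets $U$ or belongs to $S'$. This is impossible. Thus, $f$ is constant on $G$, and $K_{S'}\subseteq\cc(Z')$. Every element of $S'$ is trivial on $\cc(Z')$, so $S'$ is balanced.

\medskip
Finally, assume that $S=\emptyset$ and $\psi=\varphi$. Then $\pi$ is birational, and $H_Y=\tau(\pi^*D_Z+B_Y)$. A general complete intersection curve $\gamma\subset G$ of members of $|A|$ avoids any given subset of codimension two in $Z$. Hence $H\cdot\gamma=\tau(-K_G\cdot\gamma)\leq r\tau$.
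\end{proof}

The inequality $\tau(\varphi)>\|S\|$ may fail. In that case, we enlarge the gauge.

\begin{lemma}\label{lem:gauge}
If $S\neq\emptyset$ and $\tau(\varphi)\leq\|S\|$, then there is a gauge $\psi$, equal to $\varphi$ on $S$, with $\|S\|<\tau(\psi)\leq2\|S\|$.
\end{lemma}

\begin{proof}
Let $X_1\to X$ be a model on which the elements of $S$ are divisors. Let $Q$ be the sum of the other components of $B_{X_1}$, so that $R_S=\bigcup_kH^0(kQ)$. For rational $u>0$, let $H_u$ be the nef divisor obtained by running an $(H+uQ)$-MMP. This MMP only contracts components of $B_{X_1}$. The function $\psi_u(E):=\ord_EH_u$ satisfies
\[
\psi_u(E)=\sup\{-\tfrac1k\ord_Ef\mid 0\neq f\in H^0(k(H+uQ))\}.
\]
Define $p(E)\geq0$ by the same formula, with $Q$ in place of $H+uQ$. Then $\psi_u\geq\varphi+up$ and $\psi_{2u}\leq2\psi_u$. Also, $\psi_u=\varphi$ on $S$, and $\psi_u\leq2\varphi$ for small $u$.

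It follows that $\tau(\psi_u)\leq2\|S\|$ for small $u$, and that $\tau(\psi_{2u})\leq2\tau(\psi_u)$. Thus, it suffices to prove that any given $s$ is feasible for $\psi_u$ when $u$ is large. Indeed, we may then double $u$ until $\tau(\psi_u)$ first exceeds $\|S\|$.

The section ring of $Q$ is finitely generated, so the positive values of $p$ are bounded away from zero. There are finitely many vertical $E\in\cE$ with $p(E)=0$ and $\varphi(E)<s$. Each of them is non-negative on $R_S$ and non-trivial on its fraction field. Hence, some nonzero $h\in R_S$ vanishes along all of them.

Let $f_0=1$, and let $f_1,\dots,f_m\in R_S$ be algebraically independent. There is $k_0$ such that $\ord_E(hf_i)\geq-k_0p(E)$ for all $E\in\cE$ and all $i$. For large $u$, we obtain
\[
\ord_E(hf_i)\geq b_E-\psi_u(E)/s
\]
for every vertical $E\in\cE$. If $p(E)>0$, this follows from $\psi_u\geq up$. If $p(E)=0$, it follows from the choice of $h$. So $hf_0,\dots,hf_m\in V_1(\psi_u,s)$, and $s$ is feasible.
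\end{proof}

\section{Regular functions and dual complexes}

In this section, we prove Theorem~\ref{theorem:transference}. It is a consequence of the following structural statement.

\begin{theorem}\label{thm:tower}
There are balanced sets $\emptyset=S_0\subset S_1\subset\dots\subset S_e$ and positive numbers $t_1,\dots,t_e$ satisfying the following conditions. Writing $m_j=\trdeg K_{S_j}$, we have $n=m_0>m_1>\dots>m_e=0$, and for $1\leq j\leq e$:
\begin{enumerate}
\item $\|S_j\|\leq Ct_j$,
\item $d_{m_{j-1}}\leq C/t_j$, and
\item if $H$ has asymmetry at most $\sigma$, then $\varphi(E)\geq ct_j/\sigma$ for every $E\in\cE$ that is non-trivial on $K_{S_{j-1}}$.
\end{enumerate}
Moreover, the functions of degree at most $C/t_1$ generate $\cc(X)$, and a general point of $X$ lies on a curve of $H$-degree at most $Ct_1$.
\end{theorem}

\begin{proof}
Suppose that $S=S_{j-1}$ has been constructed and that $m_{j-1}\geq1$. Let $\tau=\tau(\varphi)$ be the threshold of $S$, and put $t_j:=\max\{\tau,\|S\|\}$. For $S=\emptyset$ we have $\tau>0$, as $\varphi$ has a positive minimum. Proposition~\ref{prop:places}, combined with Lemma~\ref{lem:gauge} when $\tau\leq\|S\|$, yields a balanced set $S_j$ satisfying (1), with $m_j<m_{j-1}$. We check (2) and (3) in two cases.

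\medskip
\emph{Case 1: $\tau>\|S\|$.} This includes the case $j=1$.

Choose a feasible $s\geq\max\{\|S\|,\tau/2\}$. Proposition~\ref{prop:functions} gives (2). For (3), take a nonzero $f\in V_k(\varphi,s)$. It has degree at most $k/s$, so $H+\frac sk\operatorname{div}f$ is effective. Its order along a vertical $E\in\cE$ is at least $sb_E$. Hence $\sigma\varphi(E)\geq s/N$.

\medskip
\emph{Case 2: $\tau\leq\|S\|$.}

Here $j\geq2$ and $t_j=\|S_{j-1}\|\leq Ct_{j-1}$. Since $K_{S_{j-1}}\subset K_{S_{j-2}}$, statements (2) and (3) follow from the same statements for $j-1$.

\medskip
The process stops after at most $n$ steps, so the constants depend only on $n$ and $N$. The last assertions are Propositions~\ref{prop:functions} and~\ref{prop:places} for $S=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:transference}]
Let $t<1/d_{n+1-i}$. If $\deg f\leq d_{n+1-i}$ and $E\in\cE(t)$, then
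\[
\ord_Ef\geq-\varphi(E)\deg f>-1.
\]
Hence $f\in R_{\cE(t)}$, and this ring has transcendence degree at least $n+1-i$. This proves that $\lambda_id_{n+1-i}\geq1$.

For the other inequality, choose $j$ with $m_j\leq n-i<m_{j-1}$. By Theorem~\ref{thm:tower}(1), we have $S_j\subseteq\cE(Ct_j)$, so $\lambda_i\leq Ct_j$. By Theorem~\ref{thm:tower}(2), we have $d_{n+1-i}\leq d_{m_{j-1}}\leq C/t_j$. This proves the inequality.

Combining the two bounds, we also obtain
\begin{equation}\label{eq:lambda-t}
ct_j\leq\lambda_i\leq Ct_j\qquad\text{whenever }m_j\leq n-i<m_{j-1}.
\end{equation}
In particular, $\lambda_1\leq Ct_1$. Thus, the functions of degree at most $C/\lambda_1$ generate $\cc(X)$.
\end{proof}

\section{Volumes and Seshadri constants}

In this section, we prove Theorem~\ref{theorem:min}. We keep the notation of Theorem~\ref{thm:tower}, and put $s_j:=\|S_j\|$. Choose a log resolution $\widetilde X$ of $(X,B)$ on which the fields $K_{S_j}$ are the function fields of a chain of fibrations. Their fibers through a general point $x$ form a flag of smooth varieties
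\[
\{x\}=F_0\subset F_1\subset\dots\subset F_e=\widetilde X.
\]
The normal bundle of $F_{j-1}$ in $F_j$ is trivial of rank $r_j:=m_{j-1}-m_j$. We denote by $B_{F_j}$ the restriction to $F_j$ of the log pull-back of $B$, and again by $H$ the pull-back of $H$.

The upper bound for the volume comes from the following estimate on singularities.

\begin{proposition}\label{prop:alpha}
Assume that $H$ has asymmetry at most $\sigma$. There is $\alpha=\alpha(n,N,\sigma)\in(0,1]$ such that, for every $j\geq 1$, every effective $T\sim_\qq H|_{F_j}$, and every divisor $E$ over $F_j$, we have
\begin{equation}\label{eq:alpha}
\alpha\ord_ET\leq\ord_EH+s_j\,a_E(F_j,B_{F_j}).
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $j$, allowing $\alpha$ to decrease at each step. There is nothing to prove on the point $F_0$. Let $\alpha'$ be a constant that works on $F_{j-1}$, and write $s=s_j\geq s_{j-1}$.

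First, we choose a model. Take $X_1\to X$ on which the elements of $S_j$ are divisors. For $i\in\{j-1,j\}$, let $Q_i$ be the sum of the components of $B_{X_1}$ that are not in $S_i$. Then $R_{S_i}=\bigcup_kH^0(kQ_i)$. We run a $Q_j$-MMP, and let $Z_j$ be the ample model. Next, we run a $Q_{j-1}$-MMP over $Z_j$, and let $Z_{j-1}$ be the relative ample model. We obtain a model $Y$ and fibrations
\[
Y\to Z_{j-1}\to Z_j\qquad\text{with}\qquad\cc(Z_i)=K_{S_i}.
\]
After the first MMP, the divisor $Q_j$ is vertical over $Z_j$. Hence, every component of $B_Y$ that dominates $Z_j$ belongs to $S_j$. Let $Y_F\to G$ be the induced fibration between the general fibers over $Z_j$. Both $Y_F$ and $G$ are of Fano type.

For an effective $T\sim_\qq H|_{F_j}$, let
\[
\Lambda(T):=B_{F_j}-H/s+T/s.
\]
Its push-forward to $Y_F$ is effective, because $\varphi(E)\leq sb_E$ for $E\in S_j$. The two resulting pairs are crepant birational, as both log canonical divisors are $\qq$-linearly trivial. Put
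\[
\ell(E):=a_E(F_j,B_{F_j})+\ord_E(H)/s>0.
\]
The log discrepancy of $\Lambda(T)$ at $E$ is $\ell(E)-\ord_E(T)/s$.

Since $H$ is semiample, a general $T_0\sim_\qq H|_{F_j}$ with small coefficients satisfies $\ord_E(T_0)/s<\ell(E)/2$ for all $E$. Let $E$ be vertical over $G$. If $E$ is not an lc place, then $\ell(E)\geq1/N$. If it is an lc place, then it is induced by an element of $\cE$ that is non-trivial on $K_{S_{j-1}}$. In this case, Theorem~\ref{thm:tower}(1) and (3) give $\ell(E)\geq c/\sigma$. By Theorem~\ref{thm:bc}, the divisor $\Lambda(T_0)$ induces on $G$ a generalized $\delta$-lc log Calabi--Yau pair $(G,B_0,\bM_0)$, with $\delta=\delta(n,N,\sigma)$.

Now, let $T$ be arbitrary, and set $T_1:=\frac{\alpha'}2T+(1-\frac{\alpha'}2)T_0$. By the induction hypothesis, $\Lambda(T_1)$ is klt on a general fiber of $Y_F\to G$. So it induces a generalized pair $(G,B_1,\bM_1)$ with $K_G+B_1+\bM_{1,G}\sim_\qq0$.

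Let $\eta$ be given by Lemma~\ref{lem:bounded}(2), and let $T_\eta:=(1-\eta)T_0+\eta T_1$. By \eqref{eq:cbf}, the log discrepancy of $\Lambda(T_\eta)$ at a vertical divisor $E$ lying over $P$ is at least
\[
m_E\bigl((1-\eta)\,a_P(G,B_0,\bM_0)+\eta\,a_P(G,B_1,\bM_1)\bigr)\geq0.
\]
Its log discrepancies at horizontal divisors are positive. Since $T_\eta\geq\frac{\eta\alpha'}2T$, inequality \eqref{eq:alpha} holds with $\alpha=\eta\alpha'/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:min}]
Choose algebraically independent functions $f_1,\dots,f_n\in R$ with $\deg f_i\leq d_i$. Counting monomials in the $f_i$ gives $H^n\geq1/(d_1\cdots d_n)$. By Theorem~\ref{theorem:transference}, we conclude that $H^n\geq c\lambda_1\cdots\lambda_n$.

The $f_i$ are local coordinates at a general point $x$. If $\gamma$ is a curve through $x$, then some $f_i$ is non-constant on $\gamma$. The effective divisor $\operatorname{div}(f_i-f_i(x))+d_nH$ passes through $x$ and does not contain $\gamma$. Hence $d_nH\cdot\gamma\geq\operatorname{mult}_x\gamma$, so
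\[
\varepsilon(H,x)\geq1/d_n\geq c\lambda_1.
\]
The curves of Theorem~\ref{thm:tower}, together with \eqref{eq:lambda-t}, give $\varepsilon(H,x)\leq Ct_1\leq C\lambda_1$.

Finally, assume that $H$ has asymmetry at most $\sigma$. We apply Proposition~\ref{prop:alpha} to the blow-up of $F_j$ along $F_{j-1}$. It shows that a nonzero section of $kH|_{F_j}$ vanishes along $F_{j-1}$ to order at most $kns_j/\alpha$. Filtering by the order of vanishing, and using that the normal bundle is trivial, we get
\[
h^0(F_j,kH)\leq(kns_j/\alpha+1)^{r_j}\,h^0(F_{j-1},kH)
\]
for sufficiently divisible $k$. Therefore
\[
H^n\leq n!\,(n/\alpha)^n\prod_js_j^{r_j}.
\]
By Theorem~\ref{thm:tower}(1) and \eqref{eq:lambda-t}, the product on the right is at most $C\lambda_1\cdots\lambda_n$.
\end{proof}

\section{Fano varieties}

In this section, we apply the previous results to anticanonical divisors.

\begin{proof}[Proof of Theorem~\ref{theorem:fano}]
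By \cite[Theorem 1.7]{Bir19}, there is $N=N(n)$ and a boundary $B$ such that $(X,B)$ is lc and $N(K_X+B)\sim0$. Since $X$ is klt, the triple $(X,B,B)$ satisfies Definition~\ref{def:triple}.

We have $\varphi(E)=a_E(X,0)$ for an lc place, and $\varphi(E)=b_E\in[1/N,1]$ for a component of $B$. If $\mu<1/N$, then a divisor computing $\mu$ is an lc place of $(X,B)$. In all cases, we obtain
\[
\mu/N\leq\min\varphi\leq N\mu.
\]
In particular, $\lambda_i\geq\lambda_1\geq\mu/N$ for every $i$. Statement (1) follows from Theorem~\ref{theorem:min}.

If $N$ divides $m$, then $H^0(-mK_X)$ is the space of regular functions on $U$ of degree at most $m$. Hence, (2) follows from the last assertion of Theorem~\ref{theorem:transference}.

Assume that $X$ is K-semistable. Its $\alpha$-invariant is at least $1/(n+1)$ by \cite{FO18}. Thus, for every effective $D\sim_\qq-K_X$ and every $E\in\cE$, we have
\[
\ord_ED\leq(n+1)\,a_E(X,0)\leq(n+1)N\varphi(E).
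\]
So the asymmetry is bounded in terms of $n$. Theorem~\ref{thm:tower}(3) with $j=1$, together with \eqref{eq:lambda-t}, gives $\lambda_1\leq C\min\varphi$. Hence $\lambda_1\asymp\mu$. The rest of (3) is Theorem~\ref{theorem:min}.
\end{proof}

\section{Examples and questions}

In this section, we show that the statements above cannot be strengthened in some natural ways. The first example concerns the asymmetry.

\begin{example}\label{ex:asym}
Let $X=\pp(1,1,k)$ with $k\geq3$, and let $H=B$ be its toric boundary. The rays of the fan are generated by $(1,0)$, $(0,1)$, and $(-1,-k)$. The only primitive vector with $\varphi<1$ is $(0,-1)$, so $\lambda_1=\lambda_2=1$. On the other hand, $H^2=(k+2)^2/k$ is unbounded.
\end{example}

The next example shows that the orders in Theorem~\ref{theorem:fano} are optimal.

\begin{example}\label{ex:sharp}
Let $n\geq2$ and $k\geq2$. Consider the primitive vectors $v_i=ke_i+e_{i+1}\in\zz^n$, with indices taken modulo $n$. Let $X$ be the toric Fano variety of the polytope with vertices $\pm v_i$. This polytope lies between two fixed multiples of the cube $[-k,k]^n$. Hence
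\[
\mld(X)\asymp k^{-1}\qquad\text{and}\qquad(-K_X)^n\asymp k^{-n}.
\]
Moreover, $h^0(-mK_X)=1$ for $1\leq m<ck$.
\end{example}

For a toric pair, Mahler's inequality bounds from below the product of the volumes of $P$ and its polar. In coregularity zero, the analog of the normalized volume of $P$ is
\[
v(\mathcal{D},H):=\sum_{z}\ \prod_{E\ni z}\varphi(E)^{-1},
\]
where $z$ runs over the zero-dimensional strata of a dlt modification and $E$ over the components of its reduced boundary. The following example shows that the corresponding inequality fails.

\begin{example}\label{ex:mahler}
Let $X=\pp^2\times\pp^1$. Let $B_h\subset X$ be the smooth total space of the pencil spanned by a triangle and a general cubic. Let $F$ be the fiber of $X\to\pp^1$ containing the triangle. By inversion of adjunction, $(X,B_h+F)$ is a log Calabi--Yau pair, and it has coregularity zero.

For $k\geq1$, the divisor $H=B_h+kF$ is ample, with $H^3=27(k+1)$. Every lc place other than $B_h$ has its center in $F$, so it satisfies $\varphi\geq k$. Fixing a dlt modification, we obtain $v(\mathcal{D},H)=O(k^{-2})$. Hence, the product $H^3\cdot v(\mathcal{D},H)$ tends to zero as $k$ grows.

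Here, a single vertex of the dual complex accounts for two minima, $\lambda_1=\lambda_2=1$. This is why we define the $\lambda_i$ through transcendence degrees, rather than through dimensions of subcomplexes.
\end{example}

We conclude with two questions.

\begin{question}
What is the optimal constant in Theorem~\ref{theorem:transference} for pairs of index one and coregularity zero? Is it attained, or approached, by toric pairs?
\end{question}

The group $\operatorname{Aut}(U)$ acts on $R$ and, when $B$ is reduced, on $\cE$. For a torus, successive minima are the starting point of the reduction theory of $\operatorname{GL}_n(\zz)$.

\begin{question}
Assume that $B$ is reduced. Is the group of components of $\operatorname{Aut}(U)$ finitely presented?
\end{question}

\end{document}
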